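\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Set}[Thm]{Set-up}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Not}[Thm]{Notation}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\Xb}{\overline X}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Spec}{Spec}

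\title[Non-divisible cycles on fibred threefolds]{Non-divisible cycles on threefolds fibred in surfaces of geometric genus one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective threefold over an algebraically closed field of characteristic $0$, fibred over a curve in surfaces with $p_g=1$ whose periods vary. Under a parity condition on the monodromy, we show that if $X$ has a non-zero holomorphic $3$-form, then $CH^2(X)/\ell$ is infinite for every prime $\ell$. This covers all threefolds of Kodaira dimension one with $p_g>0$ whose Iitaka fibration is non-isotrivial and has minimal geometric generic fibre of odd Picard number. It also applies to every product of three elliptic curves. We assume neither that $X$ is very general nor that it has good reduction at $\ell$. The cycles are lifted from finite fields, where the Tate conjecture forces them to exist.
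\end{abstract}
\maketitle

\section{Introduction}

\noindent Schoen \cite{S2} discovered that the Chow group modulo a prime $\ell$ of a smooth projective variety over $\overline\Q$ can be infinite. He studied self-fibre products of elliptic surfaces, and so treated the cube of the Fermat cubic curve for $\ell\equiv1 \bmod 3$. Scavia \cite{Sc} extended this example to all $\ell>5$. Examples that work for every prime were found by Totaro \cite{To}, following Rosenschon and Srinivas \cite{RS}, and by Diaz \cite{Di}. They are, respectively, the very general principally polarized abelian threefold and the product of three very general elliptic curves.

All these arguments depend on isogenies or on complex multiplication, and one would like to know what really causes the phenomenon. By \cite{BS} and the generalized Bloch conjecture, a threefold without holomorphic $3$-forms should have finite Chow groups modulo $\ell$. We show that, for a large class of threefolds, one holomorphic $3$-form is enough to make them infinite.

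\begin{Thm}\label{main}
Let $X$ be a smooth projective threefold with $p_g(X)>0$ over an algebraically closed field of characteristic $0$. Let $f:X\to C$ be a fibration over a curve whose smooth fibres have $p_g=1$ and whose period map on $H^2$ is not constant. Let $T\subset R^2f_*\Q$ be the orthogonal complement of the N\'eron--Severi group of the geometric generic fibre. Assume that $T$ has odd rank, or that some monodromy transformation has determinant $-1$ on $T$. Then
\[ CH^2(X)\otimes\Z/\ell \]
is infinite for every prime $\ell$. The same holds for every smooth projective variety with a dominant rational map to $X$.
\end{Thm}

\noindent The infinitely many cycles are combinations of curves in the fibres at which the Picard number jumps. Theorem \ref{general} gives a more precise statement, which also allows fibres of higher dimension.

\begin{Cor}\label{kappa}
Over an algebraically closed field of characteristic $0$, the group $CH^2(X)\otimes\Z/\ell$ is infinite for every prime $\ell$ in each of the following cases.
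\begin{enumerate}[label=(\alph*)]
\item $X$ is a smooth projective threefold of Kodaira dimension $1$ with $p_g(X)>0$, its Iitaka fibration is not birationally isotrivial, and the minimal model of the geometric generic fibre has odd Picard number.
\item $X\subset\PP^1\times\PP^3$ is a smooth hypersurface of bidegree $(m,4)$, $m\ge2$, such that $X\to\PP^1$ has the maximal number $108m$ of singular fibres.
\item $X$ is a smooth projective model of the self-fibre product of a non-isotrivial elliptic surface, and $p_g(X)>0$.
\end{enumerate}
\end{Cor}

\noindent The condition in (b) is Zariski open and dense. These hypersurfaces are simply connected and have $p_g=m-1$, and many of them are defined over $\Q$. Case (c) includes the Kuga--Sato threefold of any torsion-free subgroup of finite index in $SL_2(\Z)$, congruence or not, that has a non-zero cusp form of weight $4$.

The proof has two parts. First, we must detect non-divisibility over an algebraically closed field. Bloch and Esnault \cite{BE} do this with the $\ell$-adic Abel--Jacobi map, using holomorphic forms to control the coniveau filtration at a prime of good ordinary reduction. Farb, Kisin and Wolfson \cite{FKW} removed ordinarity for large primes of good unramified reduction. Totaro \cite{To} observed that one may lose a bounded power of $\ell$ in such arguments. We show that with this loss the Hodge--Tate map gives the required control at every prime, whatever the reduction.

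Second, we must produce the cycles. We follow Schoen's strategy \cite{S1,S2} of finding a cycle over a finite field by the Chebotarev theorem and lifting it. In his situation the cycles come from complex multiplication. In ours, an orthogonal transformation $\varphi$ with $\det(-\varphi)=-1$ has a fixed vector, and the Tate conjecture turns a Frobenius-fixed vector into a line bundle. Since $p_g=1$, deforming this line bundle imposes a single equation \cite{D2}. Parity and lifting were used in a similar way to construct rational curves on K3 surfaces \cite{BHT,LL}. The difficulty is that a lift may enlarge the residue field, which can destroy the Abel--Jacobi invariant. We prove that in characteristic $p$ the $p^2$-th power of the line bundle always lifts with the same residue field. This step is modelled on quasi-canonical liftings \cite{G} and on the regularity of difference divisors \cite{Te,Zh}.

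\begin{Rem}\label{conseq}
Every variety in Theorem \ref{main} has a Griffiths group of codimension $2$ cycles of infinite rank, and infinite unramified cohomology $H^3_{nr}(-,\Z/\ell)$ for all $\ell$; see \S5. The hypothesis $p_g(X)>0$ cannot be dropped, as a Lefschetz pencil of quartics in $\PP^3$ shows. We do not know whether the parity condition can be dropped. Our proof uses it in an essential way.
\end{Rem}

A suitable quotient of a product of three elliptic curves satisfies the hypotheses of Theorem \ref{main}. This removes the words ``very general'' from the main theorem of \cite{Di}, and the restriction on $\ell$ from \cite{S2,Sc}.

\begin{Cor}\label{elliptic}
Let $E_1,\dots,E_n$ be any elliptic curves over an algebraically closed field of characteristic $0$. Then $CH^j(E_1\times\dots\times E_n)\otimes\Z/\ell$ is infinite for every prime $\ell$ and all $2\le j\le n-1$.
\end{Cor}

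\noindent For many elliptic curves $E$ over $\Q$, the infinite rank of the Griffiths group of $E^3_{\overline\Q}$ was recently proved by Shnidman and Sweeting \cite{SS} by a different method.

\subsection*{Convention} Varieties and the fibres of fibrations are geometrically connected. Conditions on periods and monodromy refer to a model over a finitely generated field, embedded in $\C$.

\section{A Bloch--Esnault criterion at every prime}

\noindent Let $K$ be a finitely generated subfield of $\C$, with algebraic closure $\overline K\subset\C$ and absolute Galois group $G_K$. Let $X$ be a smooth projective variety over $K$, put $\Xb=X_{\overline K}$, and let $\ell$ be any prime.

\begin{Thm}\label{BE}
Suppose $H^0(X,\Omega^3_X)\ne0$. Then there are an integer $M\geq0$ and a non-zero torsion-free $G_K$-quotient
\[ H^3(\Xb,\Z_\ell(2))\to H,\qquad a\mapsto\bar a, \]
with the following property. If $n\ge M$ and $a$ becomes divisible by $\ell^n$ in $H^3(V,\Z_\ell(2))$ for some dense open $V\subset\Xb$, then $\bar a\in\ell^{n-M}H$. In particular, $\bar a=0$ if $a$ vanishes on a dense open subset.
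\end{Thm}

\noindent We use two results of $\ell$-adic Hodge theory over $\C_\ell$. All twists are trivialized.
\begin{enumerate}[label=(\Alph*)]
\item For $Z$ smooth and proper over $\C_\ell$, one has $H^i(Z,\Z_\ell)\otimes\C_\ell=H^i(Z_{\text{pro\'et}},\widehat\cO)$, and the Hodge--Tate spectral sequence degenerates. In particular its edge map $H^i(Z_{\text{pro\'et}},\widehat\cO)\to H^0(Z,\Omega^i)$ is onto (\cite[\S3]{Sch}, \cite[Theorem 13.3]{BMS}).
\item Let $R$ be an $\ell$-adically complete algebra, formally \'etale over a formal torus $\cO_{\C_\ell}\langle t_1^{\pm1},\dots,t_d^{\pm1}\rangle$, with generic fibre $U$. The quotient of $H^i(U_{\text{pro\'et}},\widehat\cO^+)$ by its $(\zeta_\ell-1)$-torsion is isomorphic, functorially in $R$, to the module $\Omega^i_R$ of continuous differential forms \cite[Theorem 8.7 and Lemma 6.4]{BMS}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{BE}]
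Embed $\overline K$ in $\C_\ell$ and let $Z$ be the rigid space attached to $X$. Since $Z$ is smooth, it contains a closed polydisc as an open subspace. It therefore contains the generic fibre $U$ of $R=\cO_{\C_\ell}\langle t_1^{\pm1},\dots,t_d^{\pm1}\rangle$, where $d=\dim X$. By (B) we get a $\Z_\ell$-linear map
\[ \eta:H^3(\Xb,\Z_\ell(2))\to H^3(U_{\text{pro\'et}},\widehat\cO^+)\to\Omega^3_R. \]
If $\eta$ were zero, the edge map in (A) would vanish after restriction to $U$. But that map is onto, and a non-zero $3$-form on $Z$ does not vanish on $U$. So $\eta\neq0$.

Suppose that $a$ is divisible by $\ell^n$ on $V$. The complement of $V$ meets $U$ inside the zero locus of some $g\in R$ of Gauss norm $1$. So $V$ contains the generic fibre of $R'=R\langle g^{-1}\rangle$, and by (B) the image of $\eta(a)$ in $\Omega^3_{R'}$ is divisible by $\ell^n$. The map $R/\ell^n\to R'/\ell^n=(R/\ell^n)[g^{-1}]$ is injective, because the Gauss norm is multiplicative. Hence
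\begin{equation}\label{divis} \eta(a)\in\ell^n\Omega^3_R. \end{equation}

Let $H$ be the quotient by $\bigcap_{\sigma\in G_K}\ker(\eta\circ\sigma)$. These kernels are saturated, so finitely many $\sigma_1,\dots,\sigma_m$ give the same intersection. Thus $H$ is non-zero and the maps $\eta\circ\sigma_i$ embed it in $\Omega=(\Omega^3_R)^{m}$. The submodules $H_n=H\cap\ell^n\Omega$ have zero intersection. By compactness, $H_{M+1}\subset\ell H$ for some $M\ge 0$. As $\Omega$ is torsion-free, induction gives $H_n\subset\ell^{n-M}H$ for $n\geq M$. Finally, the hypothesis on $a$ is inherited by each $\sigma_i a$, so (\ref{divis}) gives $\bar a\in H_n$.
\end{proof}

\section{The Abel--Jacobi map}

\begin{Not}
We keep $X$, $H$ and $M$ as in Theorem \ref{BE}. Let $A$ be the group of codimension $2$ cycles on $\Xb$ modulo algebraic equivalence, and let
\[ A_0=\ker\{A\to H^4(\Xb,\Z_\ell(2))\}. \]
Algebraically trivial classes form a divisible subgroup of $CH^2(\Xb)$, so $A/\ell^r=CH^2(\Xb)/\ell^r$. Put $J=\varinjlim_L H^1(G_L,H)$, where $L$ runs over the finite extensions of $K$ and cohomology is continuous.
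\end{Not}

\noindent Since $H$ is pure of weight $-1$, we have $H^{G_L}=0$ for all $L$. The inflation-restriction sequence then gives
\begin{equation}\label{descent} H^1(G_L,H)=J^{G_L}. \end{equation}
Let $z$ be a codimension $2$ cycle with support $|z|$ and with trivial class in $H^4(\Xb,\Z_\ell(2))$. With coefficients $\Z_\ell(2)$, there is an exact sequence
\[ 0\to H^3(\Xb)\to H^3(\Xb\setminus|z|)\to H^4_{|z|}(\Xb)\to H^4(\Xb). \]
Lift the class of $z$ in $H^4_{|z|}(\Xb)$ to $e\in H^3(\Xb\setminus|z|)$. The cocycle $c(\sigma)=\overline{\sigma e-e}$ is defined on an open subgroup of $G_K$, and its class is the Abel--Jacobi invariant $\alpha(z)\in J$. The map $\alpha$ is additive and $G_K$-equivariant.

\begin{Lem}\label{torsion}
The map $\alpha$ factors through $A_0$, and $\ell^M\alpha$ vanishes on $A_0[\ell^\infty]$.
\end{Lem}

\begin{proof}
Suppose that $\ell^nz$ is algebraically trivial. The algebraic equivalence takes place on a divisor $W\supset|z|$, so $\ell^nz$ has trivial class in $H^4_W(\Xb)$. Hence there is a class $a\in H^3(\Xb)$ that agrees with $\ell^ne$ on $\Xb\setminus W$. For $\sigma$ in an open subgroup of $G_K$, the class $\ell^n(\sigma e-e)-(\sigma a-a)$ vanishes on $\Xb\setminus W$. By Theorem \ref{BE},
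\[ \ell^nc(\sigma)=\sigma\bar a-\bar a. \]
For $n=0$ this proves the first assertion. For the second we may assume $n\ge M$. Theorem \ref{BE} gives $\bar a=\ell^{n-M}h$ with $h\in H$, and then $\ell^Mc(\sigma)=\sigma h-h$.
\end{proof}

\noindent The next statement is the descent argument of \cite{BE} and \cite{To}.

\begin{Prop}\label{criterion}
There is an integer $M'$ with the following property. If $z\in A_0$ is fixed by $G_L$ and lies in $\ell^{n+M'}A$, then $\alpha(z)\in\ell^nH^1(G_L,H)$.
\end{Prop}

\begin{proof}
Let $\ell^c$ kill the torsion of $H^4(\Xb,\Z_\ell(2))$ and put $M'=M+c$. Then $z=\ell^{n+M}w$ with $w\in A_0$. For $\sigma\in G_L$, the class $\sigma w-w$ is killed by $\ell^{n+M}$. By Lemma \ref{torsion}, $y=\ell^M\alpha(w)$ is fixed by $G_L$. So $y\in H^1(G_L,H)$ by (\ref{descent}), and $\alpha(z)=\ell^ny$.
\end{proof}

\section{A recipe for infinitude}

\subsection*{Odd fibrations}

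\begin{Set}\label{setup}
Let $X$ be a smooth projective variety of dimension $d\ge3$ over $K$ with $H^0(X,\Omega^3_X)\neq0$, and let $\xi$ be an ample class. Let $f:X\to C$ be a fibration over a curve. Let $B\subset C$ be a dense affine open subset over which $f$ is smooth, and put $Y=f^{-1}(B)$. We assume:
\begin{enumerate}[label=(\alph*)]
\item the fibres $X_b$ over $B$ have $h^{2,0}=1$ and $b_3=b_1$ (the latter is automatic if $d=3$);
\item the lines $H^{2,0}(X_b)$ do not form a flat subbundle of $R^2f_*\C$.
\end{enumerate}
We equip $H^2(X_b,\Q(1))$ with the form $\int a\cup a'\cup\xi^{d-3}$. On $B(\C)$ there is an orthogonal decomposition
\[ R^2f_*\Q(1)=N\oplus T, \]
where $N$ is spanned by the N\'eron--Severi group of the geometric generic fibre. We also write $T$ for a stalk, and $\Gamma\subset O(T)$ for the monodromy group.
\end{Set}

\begin{Def}
The fibration $f$ is \emph{odd} if $\det(-\gamma\,|\,T)=-1$ for some $\gamma\in\Gamma$.
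\end{Def}

\noindent This is the parity condition of Theorem \ref{main}. For an orthogonal transformation $\gamma$, the eigenvalues other than $\pm1$ occur in inverse pairs. So $\det(-\gamma)=-1$ means that the eigenvalue $1$ has odd multiplicity. We assume for the rest of this section that $f$ is odd.

Recall that $\Gamma$ acts semisimply and that the identity component of its Zariski closure is semisimple \cite[4.2.6, 4.2.9]{D1}.

\begin{Lem}\label{mono}
\begin{enumerate}[label=(\alph*)]
\item No non-zero vector of $T$ has a finite $\Gamma$-orbit.
\item The algebra $D=\End_\Gamma(T)$ is a field, and the form on $T$ is the trace of a symmetric $D$-bilinear form. Some $\gamma\in\Gamma$ has $\det_D(-\gamma)=-1$.
\end{enumerate}
\end{Lem}

\begin{proof}
On every connected finite \'etale cover of $B$, the variation of Hodge structure $T$ is simple. Indeed, a subvariation not containing $H^{2,0}$ consists of Hodge classes. At a very general point these lie in $N$, so the subvariation is zero. If a subvariation contains $H^{2,0}$, this applies to its orthogonal complement. Now the invariants of a subgroup of finite index in $\Gamma$ form a constant subvariation on a cover, by the theorem of the fixed part. This proves (a).

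By \cite[Proposition 1.13]{D3}, there is a decomposition of complex variations
\[ T_\C=\bigoplus_{i=1}^s W_i\otimes V_i. \]
Here the $V_i$ are irreducible and pairwise non-isomorphic as local systems, and the $W_i$ are constant. Since the variation $T$ is simple, it is isotypic as a local system over $\Q$. So the $V_i$ are Galois conjugate, and the $W_i$ have a common dimension $m$. The multiplicity of the eigenvalue $1$ of any $\gamma\in\Gamma$ is then divisible by $ms$. Hence $m$ and $s$ are odd.

Say $H^{2,0}\subset W_1\otimes V_1$. As $H^{2,0}$ is not flat, $V_1$ has at least two Hodge types. Suppose that $W_1$ also has at least two. Then each has exactly two, and both pieces of $W_1$ are lines because $h^{2,0}=h^{0,2}=1$. This gives $m=2$, which is even. So $W_1$ has a single Hodge type, and $h^{2,0}=1$ gives $m=1$.

Thus $D$ is a field of odd degree $s$, and the adjoint involution must be trivial on it. The form is therefore the trace of a unique symmetric $D$-bilinear form, which $\Gamma$ preserves. If $\det(-\gamma)=-1$, then $\det_D(-\gamma)=\pm1$ has norm $-1$, so it equals $-1$.
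\end{proof}

\subsection*{Spreading out}

We need the following case of the Tate conjecture.

\begin{Thm}[Hamacher--Yang--Zhao {\cite[Theorem A]{HYZ}}]\label{tate}
Let $\cB$ be a connected separated scheme, smooth and of finite type over $\Z$. Let $\cY\to\cB$ be smooth and projective with geometrically connected fibres. Suppose that at some complex point the fibre has $h^{2,0}=1$ and the period map of $H^2$ has non-zero differential. Then the fibres over closed points of sufficiently large residue characteristic satisfy the Tate conjecture for divisors.
\end{Thm}

\noindent For Corollaries \ref{kappa} and \ref{elliptic}, the cases of abelian surfaces \cite{Ta} and K3 surfaces \cite{MP} suffice.

Choose an integral affine scheme $S$, smooth over $\Z[1/\ell]$, with function field $K$. Choose models $\cX$, $\cB$, $\cY\subset\cX$ over $S$ of $X$, $B$, $Y$. After shrinking $S$, the following hold.
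\begin{enumerate}[label=(S\arabic*)]
\item\label{smooth} The morphisms $\cX\to S$ and $f:\cY\to\cB$ are smooth and projective, and $\cB\to S$ is a smooth curve. All three have geometrically connected fibres.
\item\label{pic} The sheaves $R^if_*\cO_{\cY}$ are locally free, and $\Pic_{\cY/\cB}$ is smooth along the identity section.
\item\label{orbit} For every geometric point $s$ of $S$, no non-zero vector of $T_\ell=T\otimes\Q_\ell$ has a finite orbit under $\pi_1(\cB_s)$.
\item\label{tateS} The fibres of $f$ over closed points satisfy the Tate conjecture for divisors.
\end{enumerate}
Indeed, \ref{pic} holds in characteristic $0$ and spreads out. For \ref{orbit}, use Lemma \ref{mono}(a) and the fact that the geometric monodromy group is constant over a dense open subset of $S$ \cite[8.18.2]{K}. Condition \ref{tateS} is Theorem \ref{tate}.

Put $\pi=\pi_1(\cB)$, and let $\pi^g$ be the image of $\pi_1(B_{\overline K})$ in $\pi$. It is a normal subgroup. The group $\pi$ preserves $N\otimes\Q_\ell$, $T_\ell$ and the form. The graph of $f$ is a relative smooth divisor in $\cX\times_S\cB$. So for a geometric point $b$ of $B$, the Gysin sequence
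\[ H^3(\Xb,\Z_\ell(2))\to H^3(\Xb\setminus X_b,\Z_\ell(2))\to H^2(X_b,\Z_\ell(1))\to H^4(\Xb,\Z_\ell(2)) \]
is a sequence of $\pi$-modules.

Let $\Lambda_0\subset H^2(X_b,\Z_\ell(1))$ be the preimage of $T_\ell$. Its image in $H^4$ is torsion, since $T_\ell$ has no $\pi^g$-coinvariants. So for large $c$ the module $\Lambda=\ell^c\Lambda_0$ is a lattice in $T_\ell$ that maps to zero in $H^4$. The kernel of the first arrow maps to zero in $H$, by Theorem \ref{BE}. Pulling back to $\Lambda$ and pushing out to $H$, we obtain an extension of $\pi$-modules
\begin{equation}\label{ext} 0\to H\to\cE\to\Lambda\to0. \end{equation}
The group $\pi^g$ acts trivially on $H$. For $\lambda\in\Lambda$, we write $\tilde\lambda$ for a lift to $\cE$.

\begin{Lem}\label{vertical}
Let $L/K$ be finite and let $b\in B(L)$. Let $\delta\in\NS(\Xb_b)^{G_L}$ have class $\lambda\in\Lambda$, and let $z$ be its image in $A$. Then $z\in A_0^{G_L}$, and $\alpha(z)\in H^1(G_L,H)$ is the class of $\sigma\mapsto\sigma\tilde\lambda-\tilde\lambda$.
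\end{Lem}

\begin{proof}
The first assertion follows from the choice of $\Lambda$. For the second, (\ref{descent}) allows us to enlarge $L$, so we may represent $\delta$ by a divisor defined over $L$. The class $e$ used to define $\alpha(z)$ then restricts on $\Xb\setminus\Xb_b$ to a lift of $\lambda$.
\end{proof}

\noindent We call the classes $z$ of Lemma \ref{vertical} \emph{vertical classes}.

\begin{Prop}\label{nonsplit}
The extension $\cE\otimes\Q$ of $\pi^g$-modules does not split.
\end{Prop}

\begin{proof}
We use singular cohomology with coefficients in $\Q_\ell$ and ignore twists. Let $N^1\subset H^3(X)$ consist of the classes that vanish on some dense open subset of $\Xb$. It comes from a rational Hodge substructure containing $\xi\cup H^1(X)$. By the Hodge--Riemann relations, the perfect pairing $\int a\cup a'\cup\xi^{d-3}$ is non-degenerate on $N^1$. A non-zero linear form on $H\otimes\Q$ corresponds under this pairing to a class $h\ne0$ orthogonal to $N^1$. Thus $h\notin N^1$.

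Put $h'=h\cup\xi^{d-3}$. The Gysin image of $H^1(X_b)$ lies in $N^1$, so $h'|_{X_b}=0$. By hard Lefschetz and the equality $b_3=b_1$, the map $\xi^{d-3}:H^3(X_b)\to H^{2d-3}(X_b)$ is bijective. Hence $h|_{X_b}=0$. Since $B$ is affine, the Leray spectral sequence gives
\[ h|_Y=h_N+h_T\in H^1(B,N\otimes\Q_\ell)\oplus H^1(B,T_\ell). \]

The dual of the Gysin sequence is the sequence of the pair $(X,X_b)$:
\[ H^{2d-4}(X)\to H^{2d-4}(X_b)\to H^{2d-3}(X,X_b)\to H^{2d-3}(X). \]
As $b$ varies, this is the sequence of cohomology sheaves attached to the restriction map $R\mathrm{pr}_*\Q_\ell\to Rf_*\Q_\ell$, where $\mathrm{pr}:X\times B\to B$ is the projection. The obstruction to lifting $h'$ to a flat section of $H^{2d-3}(X,X_b)$ is therefore, up to sign, the image of $h'|_Y$ in
\[ H^1\bigl(B,R^{2d-4}f_*\Q_\ell/H^{2d-4}(X)\bigr). \]
(Both classes are computed by integrating $h'$ over the tubes swept out by cycles in the fibres.) The image of this obstruction in $H^1(B,T_\ell^\vee)\cong H^1(B,T_\ell)$ is $\pm h_T$.

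Suppose that $\cE\otimes\Q$ splits. Then so does its dual, and $h_T=0$. After shrinking $B$, there is a finite \'etale cover $B'\to B$ over which $N$ is spanned by divisors $W_j$ on $Y'=Y\times_BB'$. On $Y'$ the class $h$ has the form $\sum a_j\cup[W_j]$ with $a_j\in H^1(B')$. So it vanishes off the $W_j$. Taking traces, $h$ vanishes on a dense open subset of $\Xb$, contrary to $h\notin N^1$.
\end{proof}

\subsection*{Frobenius elements}

By Lemma \ref{mono}, $T_\ell=\bigoplus_{\fl|\ell}T_\fl$, where $\fl$ runs over the primes of $D$ above $\ell$. Each $T_\fl$ is an irreducible $\Q_\ell[\pi^g]$-module with endomorphism field $D_\fl$. The group $\pi/\pi^g$ acts on $D\otimes\Q_\ell=\End_{\pi^g}(T_\ell)$ through a finite group. We replace $K$ by a finite extension, keeping the same $H$, so that this action is trivial. Then $\pi$ acts on each $T_\fl$ by $D_\fl$-linear isometries.

By Proposition \ref{nonsplit}, we can fix $\fl$ such that the preimage $\cE_\fl$ of $T_\fl$ in $\cE\otimes\Q$ is a non-split extension of $\pi^g$-modules. Let $\pi^u$ be the kernel of $\pi^g\to GL(T_\ell)$.

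\begin{Lem}\label{unip}
There is an integer $n$ such that, for every $\lambda\in\Lambda\cap T_\fl$ not in $\ell\Lambda$, some $u\in\pi^u$ satisfies $(u-1)\tilde\lambda\notin\ell^nH$.
\end{Lem}

\begin{proof}
The compact $\ell$-adic Lie group $G=\pi^g/\pi^u$ has semisimple Zariski closure. A linear Lie algebra and its algebraic hull have the same derived algebra \cite[Corollary 7.9]{Bo}, so the Lie algebra of $G$ is semisimple. Hence every continuous finite-dimensional $\Q_\ell$-representation of $G$ is semisimple. It follows that $\pi^u$ acts non-trivially on $\cE_\fl$.

For $u\in\pi^u$, the operator $u-1$ induces a linear map $T_\fl\to H\otimes\Q$. The common kernel of these maps is a proper $\pi^g$-stable subspace, so it is zero. The lemma follows from the compactness of $(\Lambda\cap T_\fl)\setminus\ell\Lambda$.
\end{proof}

\noindent We fix this $n$. It depends only on the action of $\pi^g$, so it does not change when $K$ is enlarged.

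\begin{Prop}\label{frob}
Suppose that $G_K$ acts trivially on $H/\ell^n$. Then there are a closed point $x\in\cB$, with Frobenius element $\varphi\in\pi$, and a line bundle $\cL$ on $X_x$ whose class $\lambda$ lies in $\Lambda$ and satisfies
\[ (\varphi-1)\tilde\lambda\notin\ell^nH. \]
\end{Prop}

\begin{proof}
If $g\in\pi$ fixes $\lambda$, then the class of $(g-1)\tilde\lambda$ in $H/\ell^n\subset\cE/\ell^n$ does not depend on the lift. It depends only on $\lambda$ modulo $\ell^n\Lambda$ and on the action of $g$ on $\cE/\ell^n$.

The set $\Pi=\{g\in\pi:\det_{D_\fl}(-g\,|\,T_\fl)=-1\}$ is open, and it is non-empty by Lemma \ref{mono}(b). Each of its elements fixes a non-zero vector of $T_\fl$. Choose $g\in\Pi$ whose fixed space in $T_\fl$ has minimal dimension, and choose a fixed vector $\mu\in\Lambda\cap T_\fl$ not in $\ell\Lambda$. For $u\in\pi^u$ we have
\[ (gu-1)\tilde\mu\equiv(g-1)\tilde\mu+(u-1)\tilde\mu \pmod{\ell^nH}. \]
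By Lemma \ref{unip}, after replacing $g$ by some $gu$ we may assume that $(g-1)\tilde\mu\notin\ell^nH$.

By minimality, the rank of $g'-1$ on $T_\fl$ is constant for $g'$ near $g$, so its kernel varies continuously. Thus every $g'$ close enough to $g$ acts as $g$ on $\cE/\ell^n$ and fixes a vector $\mu'\in\mu+\ell^n\Lambda$. By the Chebotarev theorem \cite[Theorem 7]{Se}, we may take for $g'$ a Frobenius element $\varphi$ of a closed point $x$.

By \ref{tateS}, the map
\[ \Pic(X_x)\otimes\Z_\ell\to H^2(X_{\bar x},\Z_\ell(1))^{\varphi} \]
is onto. (The integral statement follows from the rational one: $\NS(X_{\bar x})\otimes\Z_\ell$ is saturated by the Kummer sequence, and over a finite field every invariant N\'eron--Severi class comes from a line bundle.) Let $P\subset\Pic(X_x)$ be the subgroup orthogonal to the specialization of $N$. It is defined by integral linear equations, so $P\otimes\Z_\ell$ maps onto $\Lambda_0^\varphi$. As $\ell^n\Lambda$ is open in $\Lambda_0$, some $\cL\in P$ has class in $\mu'+\ell^n\Lambda$.
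\end{proof}

\subsection*{Lifting without changing the residue field}

\begin{Prop}\label{lift}
Let $x\in\cB$ be a closed point of residue characteristic $p$, and put $R=\widehat\cO_{\cB,x}$. Let $\cL$ be a line bundle on $X_x$ whose class is a non-zero element of $T_\ell$. Then $R$ has a regular local quotient $O$, flat over $S$, such that $\cL^{p^2}$ extends to $\cY_O$.
\end{Prop}

\begin{proof}
Let $\fm$ be the maximal ideal of $R$. For an ideal $\fa\subset\fm$, say that $\cL$ \emph{extends modulo $\fa$} if it comes from a line bundle on $\cY_{R/\fa}$.

Consider first ideals of finite colength. Two extensions of $\cL$ differ by a deformation of the trivial bundle, and such deformations are unobstructed by \ref{pic}. Hence:
\begin{enumerate}
\item[$(*)$] if $\cL$ extends modulo $\fb\subset\fa$, then every extension modulo $\fa$ extends modulo $\fb$.
\end{enumerate}
So extensions modulo $\fa_1$ and $\fa_2$, if they exist, can be chosen to agree modulo $\fa_1+\fa_2$. They then glue to an extension modulo $\fa_1\cap\fa_2$. Thus for each $m$ there is a smallest ideal $I_m\supset\fm^m$ modulo which $\cL$ extends, and $I_m=I_{m+1}+\fm^m$. Put $I(\cL)=\bigcap_m I_m$. By $(*)$ and Grothendieck's existence theorem, $\cL$ extends modulo an arbitrary ideal $\fa$ if and only if $I(\cL)\subset\fa$.

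Write $I=I(\cL)$ and choose an extension of $\cL$ modulo $I$. Since $R^2f_*\cO_\cY$ has rank one, the obstruction to extending it modulo $I^2$ is an element $\theta\in I/I^2$. The obstruction for its $j$-th power is $j\theta$. Let $I^2\subset\fb\subset I$. Applying $(*)$ modulo all powers of $\fm$, we see that $j\theta\in\fb/I^2$ if and only if $I(\cL^j)\subset\fb$. Therefore
\[ I(\cL^j)+I^2=(j\theta)+I^2. \]
For $j=1$, Nakayama's lemma shows that $I$ is principal. For $j=p$ we obtain
\begin{equation}\label{recursion} I(\cL^p)+I^2=pI+I^2. \end{equation}

All of this applies to the powers of $\cL$. Write $I(\cL^{p^i})=(\Theta_i)$. Let $s\in S$ be the image of $x$, so that $R/\fm_sR$ is the completed local ring of the curve $\cB_s$ at $x$. We claim that $\Theta_i\notin\fm_sR$. Otherwise $\cL^{p^i}$ would extend over this ring. Its class would then be algebraic on the geometric generic fibre over $\cB_s$, and so would have a finite monodromy orbit. This contradicts \ref{orbit}.

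In particular $\Theta_i\neq0$. By (\ref{recursion}) we can write
\[ \Theta_{i+1}=\Phi_i\Theta_i,\qquad(\Phi_i,\Theta_i)=(p,\Theta_i). \]
So each $\Phi_i$ lies in $\fm$, whence $\Theta_1\in\fm^2$ and $p\in(\Phi_1)+\fm^2$. But $p\notin\fm^2$, because $\cB$ is smooth over $\Z$. Hence $\Phi_1\notin\fm^2$, and $O=R/(\Phi_1)$ is a regular local ring. It is flat over $S$, because $\Phi_1$ is non-zero in the domain $R/\fm_sR$. Finally, $\cL^{p^2}$ extends over $O$ because $\Phi_1$ divides $\Theta_2$.
\end{proof}

\begin{Cor}\label{new}
For every finite extension $K'/K$, there are a finite extension $L/K'$ and a vertical class $z\in A_0^{G_L}$ such that $\alpha(z)$ has non-zero image in $H^1(G_L,H/\ell^n)$.
\end{Cor}

\begin{proof}
Since $n$ does not change when $K$ is enlarged, we may assume that $K=K'$ and that $G_K$ acts trivially on $H/\ell^n$. Take $x$, $\varphi$, $\cL$ and $\lambda$ from Proposition \ref{frob}; note that $\lambda\ne0$. Let $O$ be as in Proposition \ref{lift} and let $F$ be its fraction field. By flatness, $F$ contains $K$.

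We obtain a point $b\in B(F)$ and a line bundle on $X_b$ with class $p^2\lambda$. This class does not lie in $N\otimes\Q_\ell$, so $b$ does not map to the generic point of $B$. Thus $b$ is algebraic over $K$. N\'eron--Severi groups do not change under extension of algebraically closed fields, so the line bundle defines a class $\delta\in\NS(\Xb_b)$. Let $L$ be the finite extension of $K$ for which $G_L$ is the stabilizer of $(b,\delta)$, and let $z$ be the associated vertical class.

The group $G_F$ maps into $G_L$. Since $O$ is normal, $G_F$ maps onto $\pi_1(\Spec O)$. Since $O$ is complete with the same residue field as $x$, we have $\pi_1(\Spec O)=\pi_1(x)$. Hence some $\sigma\in G_L$ acts on $\cE$ as $\varphi$. By Lemma \ref{vertical}, the image of $\alpha(z)$ in
\[ H^1(G_L,H/\ell^n)=\operatorname{Hom}(G_L,H/\ell^n) \]
sends $\sigma$ to $p^2(\varphi-1)\tilde\lambda$. This is non-zero, as $p\ne\ell$.
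\end{proof}

\begin{Thm}\label{general}
Let $f$ be an odd fibration as in Set-up \ref{setup}, and let $\ell$ be any prime. For large $r$, the vertical classes have infinite image in $CH^2(\Xb)/\ell^r$. In particular, $CH^2(\Xb)/\ell$ is infinite.
\end{Thm}

\begin{proof}
Let $r\ge n+M'$, with $M'$ as in Proposition \ref{criterion}. Suppose that every vertical class is congruent modulo $\ell^rA$ to one of the vertical classes $z_1,\dots,z_t$. Choose a finite extension $K'/K$ such that $G_{K'}$ fixes each $z_i$ and each $\alpha(z_i)$ vanishes in $H^1(G_{K'},H/\ell^n)$. Take $L$ and $z$ from Corollary \ref{new}. For some $i$ we have $z-z_i\in\ell^rA$. By Proposition \ref{criterion}, $\alpha(z-z_i)$ vanishes in $H^1(G_L,H/\ell^n)$. Then so does $\alpha(z)$, a contradiction.

The last assertion holds because $CH^2(\Xb)/\ell^r$ is a successive extension of quotients of $CH^2(\Xb)/\ell$.
\end{proof}

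\section{Applications}

\subsection*{Proof of Theorem \ref{main}}

Let $k$ be the ground field, and descend $f$ to a finitely generated subfield $K$. Chow groups modulo $\ell$ do not change under the extension $k/\overline K$ \cite{Le}. So $CH^2(X)/\ell$ is infinite by Theorem \ref{general}. By \cite{MS}, the group $CH^2(X)[\ell]$ is finite, so the torsion subgroup of $CH^2(X)$ is finite modulo $\ell$. Hence $Q/\ell$ is infinite, where $Q=CH^2(X)/\text{torsion}$.

Now let $X'$ dominate $X$. Blowing up a smooth centre adds to $CH^2$ a group of cycles of codimension at most $1$ on the centre, and such a group is finite modulo $\ell$. So we may assume that there is a surjective morphism $g:X'\to X$. Let $e$ be its relative dimension and let $\xi'$ be an ample class on $X'$. There is an integer $m>0$ with $g_*(g^*z\cdot\xi'^e)=mz$ for all $z$. If $CH^2(X')/\ell$ were finite, then $mQ$ would have finite image in $Q/\ell^j$ for every $j$. But for $j=v_\ell(m)+1$ this image is isomorphic to $Q/\ell$. \qed

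\medskip
We also justify Remark \ref{conseq}. Let $X'$ be a smooth projective variety over $k$ with $CH^2(X')/\ell$ infinite. The quotient of $CH^2(X')$ by homological equivalence is finitely generated. The algebraically trivial classes form a divisible group, so torsion classes in the Griffiths group lift to torsion classes in $CH^2(X')$. By \cite{MS} again, the Griffiths group modulo torsion is infinite modulo $\ell$. Being torsion-free, it must have infinite rank. The assertion on unramified cohomology follows from the Bloch--Ogus exact sequence \cite{BO}
\[ H^3_{nr}(X',\Z/\ell(2))\to CH^2(X')/\ell\to H^4(X',\Z/\ell(2)). \]

\subsection*{Proof of Corollary \ref{kappa}}

(a) By the last assertion of Theorem \ref{main}, we may assume that the Iitaka fibration is a morphism. A general fibre has Kodaira dimension $0$, and a non-zero $3$-form on $X$ induces a non-zero $2$-form on it. So its minimal model is a K3 surface or an abelian surface. The period map is non-constant by the local Torelli theorem. The rank of $T$ is $22-\rho$ or $6-\rho$, where $\rho$ is the odd Picard number in the statement.

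(b) Here $K_X=\cO(m-2,0)$, so $p_g(X)>0$. The discriminant of quartic surfaces has degree $108$, and our hypothesis is that its pull-back to $\PP^1$ has distinct roots. This defines an irreducible open subset of the parameter space, over which the punctured lines $B$ form a topological fibre bundle. So the monodromy group is the same for all such $X$.

For very general $X$, two given fibres are non-isomorphic quartics of Picard number $1$, by the Noether--Lefschetz theorem. Then $T$ is the whole primitive cohomology, and by Lemma \ref{mono}(a) it has no non-zero vector with finite orbit. This last property passes to every $X$ in (b). Since $N$ has finite monodromy, $T$ has rank $21$ for every such $X$. The period map is non-constant because the monodromy is infinite.

(c) The geometric generic fibre is the square of an elliptic curve without complex multiplication, so $T$ has rank $3$. \qed

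\subsection*{Proof of Corollary \ref{elliptic}}

It suffices to treat $n=3$ and $j=2$. Indeed, take the exterior product with a subvariety of $E_4\times\dots\times E_n$ that is a product of $j-2$ points and of the remaining curves. This operation has a left inverse on Chow groups, given by intersecting with a complementary product and pushing forward.

By the last assertion of Theorem \ref{main}, we may replace the $E_i$ by isogenous curves. Each isogeny class is infinite, so we may assume that
\[ E_i:\ y_i^2=x_i(x_i-1)(x_i-a_i), \]
where no non-empty subproduct of $a_1a_2a_3$ equals $1$. Let $X$ be a smooth projective model of
\[ w^2=\prod_{i=1}^3x_i(x_i-1)(x_i-a_i) \]
on which $t=x_1x_2x_3$ defines a morphism $f:X\to\PP^1$. Setting $w=y_1y_2y_3$ gives a dominant rational map from $E_1\times E_2\times E_3$ to $X$. The form $dx_1\wedge dx_2\wedge dx_3/w$ has regular pull-back, so it is regular and $p_g(X)>0$. It remains to check the hypotheses on $f$, which we may do over $\C$.

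For $t\neq0,\infty$, the surface $x_1x_2x_3=t$ in $(\PP^1)^3$ is a smooth del Pezzo surface of degree $6$. The fibre $X_t$ is birational to its double cover branched along the six smooth curves $x_i=1$ and $x_i=a_i$. The sum of these curves is twice an anticanonical divisor. Two of them with the same index $i$ are disjoint, and two with different indices meet transversally at one point. So for general $t$ the double cover is a K3 surface with $12$ nodes. Three branch curves are concurrent exactly when $t=c_1c_2c_3$ with $c_i\in\{1,a_i\}$. For $t=1$ this happens only at the point $(1,1,1)$.

Near this point put $u_i=\log x_i$ and $s=\log t$. After multiplying $w$ by a unit, the family becomes
\[ w^2=u_1u_2u_3,\qquad u_1+u_2+u_3=s. \]
The fibre $s=0$ has a $D_4$ singularity, and nearby fibres have three nodes. Once these nodes are resolved, the local fibre has a negative definite $H_2$ of rank $4$. The orthogonal complement of the three exceptional curves is spanned over $\Q$ by the class $\nu$ of the sphere that doubly covers the triangle $\{u_i/s\ge0\}$. The equations are weighted homogeneous, so the local monodromy is $w\mapsto-w$. It fixes the exceptional classes and sends $\nu$ to $-\nu$. The family is equisingular away from this point. Hence the monodromy $\gamma$ around $t=1$ acts on the $H^2$ of the K3 surface as the reflection in $\nu$.

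The holomorphic $2$-form $\omega_s$ on the fibre is locally a unit times $du_1\wedge du_2/w$. Integrating over the triangle gives
\[ \int_\nu\omega_s=c\,s^{1/2}(1+O(s)),\qquad c\neq0. \]
So $\nu\notin N$. Since $\gamma$ preserves both $N$ and $T$, we get $\nu\in T$ and $\det(\gamma\,|\,T)=-1$. Finally, $\int\omega_s\wedge\overline{\omega}_s$ stays bounded away from $0$ as $s\to0$. The ratio $|\int_\nu\omega_s|^2/\int\omega_s\wedge\overline\omega_s$ is therefore non-zero and tends to $0$, so the period map is not constant. Theorem \ref{main} now applies. \qed

\end{document}
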